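# Covering sets by Lipschitz graphs in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $N$ points of $\mathbb R^n$ lie on $O(N^{1/n})$ Lipschitz graphs, and that any set of measure $V>0$ is covered by Lipschitz slabs of total thickness $O(V^{1/n})$. The Lipschitz constant and the finitely many directions depend only on $n$. This extends the Erdős–Szekeres theorem and the planar covering theorem of Alberti, Csörnyei and Preiss to all dimensions, with the optimal exponent. We also obtain an endpoint multilinear Kakeya inequality for Lipschitz curves. A separate argument proves the converse of Rademacher's theorem for arbitrary null sets.

## 1. Introduction

Let $n\ge2$. For a unit vector $w$, let $P_w$ be the orthogonal projection onto $w^\perp$.

- An *$L$-graph in direction $w$* is a set $\{x: w\cdot x=\varphi(P_wx)\}$, where $\varphi:w^\perp\to\mathbb R$ is $L$-Lipschitz.
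- The set $\{x:|w\cdot x-\varphi(P_wx)|\le t/2\}$ is an *$L$-slab of thickness $t$*.
- A *$\delta$-curve in direction $w$* is a set $\{tw+\psi(t):t\in\mathbb R\}$, where $\psi:\mathbb R\to w^\perp$ is $\delta$-Lipschitz.

Bate, Kangasniemi and Orponen [3] derive Cheeger's differentiation theorem from the principle that a set traversed by many Lipschitz curves in transversal directions must be large. The dual principle is that a small set can be covered by few Lipschitz graphs. We prove lossless forms of both.

### Previous results

*The plane.* By the Erdős–Szekeres theorem, $N$ points of $\mathbb R^2$ lie on $O(\sqrt N)$ 1-graphs in the two coordinate directions. Alberti, Csörnyei and Preiss [1, 2] deduced a covering theorem by slabs, on which they based their structure theory of planar null sets. They left the extension to higher dimensions open.

*Finite sets.* Matoušek asked whether any $N$ points of $\mathbb R^n$ include $cN^{1-1/n}$ points on one $L$-graph in a coordinate direction. Alberti, Csörnyei and Preiss showed that this is false (see [11]). Dilworth's theorem gives $cN^{1/2}$ points. The best published bound I know in $\mathbb R^3$ is Matoušek's $N^{1/2}\phi(N)$, where $\phi(N)\to\infty$ [11].

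*Curves.* Guth [8, Theorem 7] proved a multilinear Kakeya inequality for $n$ families of $\delta$-curves, with a loss $S^{\epsilon}$ on a cube of side $S$ and with $\delta=\delta(\epsilon)$. Because of this loss, the method of [3] bounds only the dimension of a measure.

*Measures.* By work of De Philippis and Rindler [6], a measure on $\mathbb R^n$ with $n$ independent Alberti representations is absolutely continuous. Marchese [10] showed that, for a singular measure $\mu$, $\mu$-almost every point can be covered by slabs of arbitrarily small total thickness. These statements give no rate and do not cover every point of a null set.

*Sets.* Csörnyei and Jones announced a qualitative structure theorem for null sets in $\mathbb R^n$ (see [8]). To my knowledge no proof has appeared. Recently Gáspár [7] solved Laczkovich's problem by proving a $V^{1/n}$ bound for coverings by "generalized strips". These are defined through proximal maps and need not be neighbourhoods of graphs.

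### New results

The obstruction found by Alberti, Csörnyei and Preiss disappears if one allows more than $n$ directions.

**Theorem A.** *For every $n\ge 2$ there are constants $L,C$ and unit vectors $w_1,\dots,w_m$ with the following properties.*

1. *Every set of $N$ points in $\mathbb R^n$ is covered by at most $CN^{1/n}$ $L$-graphs with directions among the $w_j$. In particular, one such graph contains at least $N^{1-1/n}/C$ of the points.*
2. *Every set in $\mathbb R^n$ of outer measure less than $V$ is covered by countably many $L$-slabs, with directions among the $w_j$, of total thickness at most $CV^{1/n}$.*

Grids and balls show that the exponents are optimal.

**Theorem B.** *Let $p=n/(n-1)$. With the same directions, there are $\delta_1,C>0$ depending only on $n$ such that the following holds. If $\mathbb P_j$ is a Borel probability measure on $\delta_1$-curves in direction $w_j$, for $1\le j\le m$, then*
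$$\int_{\mathbb R^n}\prod_{j=1}^m\mathbb P_j\{\gamma:\operatorname{dist}(x,\gamma)\le1\}^{p/m}\,dx\le C .$$
*Consequently, any measure $\mu$ satisfying $\mu\le\int\mathcal H^1|_\gamma\,d\mathbb P_j(\gamma)$ for all $j$ has a density of $L^{p}$ norm at most $C$.*

For $m=n$ and coordinate directions, this would be Guth's inequality without the loss. Section 6 shows that this version is false for every $n\geq 3$ and every $\delta_1>0$.

Theorems A and B are the main results, and their proofs use only classical tools. In Section 7 we also extend the principal application of the planar theory.

**Theorem C.** *For every Lebesgue null set $E\subset\mathbb R^n$ there is a Lipschitz map $\mathbb R^n\to\mathbb R^n$ that is differentiable at no point of $E$.*

This statement belongs to the announced work of Alberti–Csörnyei–Preiss and Csörnyei–Jones, and I claim only the proof. That proof is independent of Theorem A and relies on [7].

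## 2. An entropy inequality

Logarithms are to base 2, $B(x,r)$ is an open ball, and $\mathbb E_w$ denotes the average over the unit sphere. Constants $C,c$ depend only on $n$.

A set $\Gamma$ is a *$(w,\delta)$-chain* if
$$|P_w(x-y)|\le\delta\,|w\cdot(x-y)|\qquad\text{for all }x,y\in\Gamma .$$

Let $\mu$ be a probability measure with finite support $A$, and let $\mathcal P$ be a partition of $A$. Call a chain in $A$ *transversal* if it has at most one point in each cell. Call $a:A\to(0,1]$ *admissible* for $w$ and $\mathcal P$ if $\sum_{x\in\Gamma}a(x)\le1$ for every transversal $(w,\delta)$-chain $\Gamma$. Put
$$h_w(\mu,\mathcal P)=\inf_{a\text{ admissible}}\int\log\frac1a\,d\mu,\qquad H(\mu,\mathcal P)=\sum_{S\in\mathcal P}\mu(S)\log\frac1{\mu(S)},$$
$$\Phi(\mu,\mathcal P)=\mathbb E_w h_w(\mu,\mathcal P)-\frac1nH(\mu,\mathcal P).$$
As a function of $w$, $h_w$ is Borel and takes finitely many values. We omit $\mathcal P$ when it is the partition into points. In that case $h_w$ is an instance of Körner's graph entropy, in the form given in [5].

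**Theorem D.** *There are $\delta,C>0$ depending only on $n$ such that $\Phi(\mu)\le C$ for every finitely supported probability measure $\mu$ on $\mathbb R^n$.*

The proof is an induction based on a chain rule. Let $\mu_S$ be the normalized restriction of $\mu$ to $S$. If $\mathcal P'$ refines $\mathcal P$, then
$$\Phi(\mu,\mathcal P')\le\Phi(\mu,\mathcal P)+\sum_{S\in\mathcal P}\mu(S)\,\Phi(\mu_S,\mathcal P'|_S).\tag{1}$$
Indeed, $H$ satisfies the corresponding identity. Suppose $a_0$ is admissible for $\mathcal P$ and each $a_S$ is admissible for $\mathcal P'|_S$. The function equal to $a_0a_S$ on $S$ is then admissible for $\mathcal P'$, since its sum over a $\mathcal P'$-transversal chain $\Gamma$ is at most $\sum_S\max_{\Gamma\cap S}a_0\le1$. This gives (1).

An induction on scales normally loses a constant at each step. We adapt the steps to $\mu$ so that averaging over directions gains more than is lost. Let $k$ be an integer, sufficiently large in terms of $n$, and set
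$$\varepsilon=2^{-k},\qquad\delta=\varepsilon^6 .$$
**In the next two lemmas and their proofs, constants do not depend on $k$.** Call $x$ *heavy* if $\mu(\{x\})\ge\varepsilon$, and *light* otherwise. Let $\beta$ be the total mass of the heavy points.

**Lemma 1 (choice of scales).** *There is a partition $\mathcal P$ of $A$ such that each heavy point is a cell, each other cell $S$ has a number $r_S>0$ with*
$$\operatorname{diam}S\le r_S,\qquad \mu(B(x,\varepsilon r_S))<\varepsilon\quad(x\in S),$$
*and*
$$\mathbb E_wh_w(\mu,\mathcal P)\le\frac1{2n}H(\mu,\mathcal P)+k\beta+C\log k .$$

**Lemma 2 (gain).** *Let $r>0$ and $\varepsilon\le\kappa\le1$. Let $\nu$ be a probability measure with finite support of diameter at most $r$, such that $\nu(B(x,\varepsilon r))\le\kappa$ for all $x\in\operatorname{spt}\nu$. Then $\operatorname{spt}\nu$ has a partition $\mathcal Q$ into sets of diameter less than $\varepsilon r$ with*
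$$\Phi(\nu,\mathcal Q)\le\frac1n\log\kappa+C\log k .$$

*Proof of Theorem D.* Take $\mathcal P$ from Lemma 1. For each light cell $S$, apply Lemma 2 to $\mu_S$ with $r=r_S$ and $\kappa_S=\min(1,\varepsilon/\mu(S))$. Let $\mathcal P'$ be the resulting refinement. Since $\log\kappa_S\le0$,
$$\frac1n\log\kappa_S\le\frac1{2n}\log\kappa_S\le\frac1{2n}\Big(\log\frac1{\mu(S)}-k\Big).$$
By (1),
$$\Phi(\mu,\mathcal P')\le-\frac{H(\mu,\mathcal P)}{2n}+k\beta+\frac{H(\mu,\mathcal P)-k(1-\beta)}{2n}+C\log k\le 2k\beta-\frac{k}{2n}+C\log k .$$
Fix $k=k(n)$ so large that the right side is at most $2k\beta$.

We show that $\Phi(\mu)\le2k$ by induction on the size of the support. For a point mass, $\Phi=0$. Each light cell of $\mathcal P'$ has mass less than $\varepsilon$, so it is a proper subset of $A$. The other cells are single points. By (1) and the induction hypothesis,
$$\Phi(\mu)\le2k\beta+(1-\beta)\,2k=2k.\qquad\square$$

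## 3. Proof of Lemma 1

**Scales.** For $\theta\in\Theta=\{1,\frac12,\dots,2^{-k}\}$ put
$$R_\theta(x)=\min\{t\ge0:\mu(\overline B(x,t))\ge\theta\}.$$
This function is 1-Lipschitz, and it is positive at light points. For each light $x\in A$, choose $\theta=\theta(x)\in\Theta$ maximizing $\theta/R_\theta(x)^{n-1}$. Let $r=r(x)$ be the integer power of 2 with $r\le R_\theta(x)<2r$.

Maximality gives $R_\varepsilon(x)\ge\varepsilon R_\theta(x)\geq\varepsilon r$. Since $A$ is finite,
$$\mu(B(x,\varepsilon r))<\varepsilon.\tag{2}$$
It also gives
$$\mu(\overline B(x,t))\le2\theta\,(t/r)^{n-1}\qquad(t\ge2r).\tag{3}$$
To see this, take the largest $\theta'\in\Theta$ not exceeding the left side. Then $R_{\theta'}(x)\le t$, so $\theta'\le\theta(t/r)^{n-1}$.

**Cells.** For each $\theta$, go through the balls $\overline B(z,R_\theta(z))$, $z\in A$, in order of nondecreasing radius. Keep a ball if it is disjoint from those already kept. Let $Z_\theta$ be the set of centres of the kept balls. Each ball has mass at least $\theta$, so $\#Z_\theta\le2^k$.

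For each light $x$, with $\theta=\theta(x)$, the ball $\overline B(x,R_\theta(x))$ meets a kept ball of no larger radius. Its centre $z=z(x)\in Z_\theta$ satisfies
$$R_\theta(z)<2r,\qquad|x-z|<4r.\tag{4}$$
Call $(\theta,z,r)$ the *label* of $x$. Divide the points with each given label into at most $C$ cells $S$ of diameter at most $r_S:=r$. Together with the heavy singletons, these cells form $\mathcal P$. By (2), it remains only to estimate $h_w$.

**Aligned points.** We use the bound
$$\operatorname{Prob}_w\{|P_wv|\le t|v|\}\le Ct^{n-1}\qquad(v\neq0).\tag{5}$$
Call a point $x$ with label $(\theta,z,r)$ *$w$-aligned* if
$$|x-z|\ge r/2\quad\text{and}\quad|P_w(x-z)|\le c_0|x-z|.$$
By (5), we can fix $c_0=c_0(n)>0$ so that each point is aligned with probability at most $1/(2n)$. We may assume $\delta\le c_0/32$.

Let $\Gamma$ be a transversal $(w,\delta)$-chain, and let $\Gamma'$ be the set of its non-aligned light points. We claim:

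$(*)$ *For each pair $(\theta,z)$, at most $C$ points of $\Gamma'$ have a label of the form $(\theta,z,r)$.*

By transversality, it suffices to bound the number of values of $r$ that occur. If $|x-z|<r/2$, then $r\le R_\theta(x)\le R_\theta(z)+r/2$. With (4), this gives $R_\theta(z)/2<r\le2R_\theta(z)$, which allows at most two values of $r$.

Among the remaining points, let $x$ have the largest value $r$, and let $x'$ be another, with value $r'$. Then
$$c_0r/2<|P_w(x-z)|\le|x'-z|+\delta|x-x'|\le4r'+8\delta r .$$
Hence $c_0r/16\le r'\le r$. This proves $(*)$.

**Counting centres.** For $x$ with label $(\theta,z,r)$, define
$$N_w(x)=\#\{z'\in Z_\theta:\ R_\theta(z')\le2r,\ \ |P_w(z'-x)|\le8r+\delta|z'-x|\}.$$
The centre $z$ is counted, so $N_w(x)\ge1$. More generally, suppose that $x,x'\in\Gamma$ and that $x'$ has label $(\theta,z',r')$ with $r'\le r$. Then $z'$ is counted, because
$$|P_w(z'-x)|\le4r+\delta|x'-x|\le8r+\delta|z'-x|.$$

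List the points of $\Gamma'$ with a given $\theta$ as $x_1,\dots,x_J$, in order of nondecreasing $r$. By $(*)$, we have $J\le C2^k$ and $N_w(x_i)\ge i/C$. Summing the harmonic series, and then summing over $\theta$, gives
$$\sum_{x\in\Gamma'}\frac1{N_w(x)}\le C_1k^2.\tag{6}$$

Next we average $N_w(x)$ over $w$. For $i\ge0$, consider the centres $z'\in Z_\theta$ with $R_\theta(z')\le2r$ and $|z'-x|\le2^ir$. Their balls are disjoint and lie in $\overline B(x,(2^i+2)r)$. By (3), there are at most $\min(C2^{i(n-1)},2^k)$ of them. By (5), a centre with $|z'-x|>2^{i-1}r$ is counted with probability at most $C2^{-i(n-1)}+C\delta$. Therefore
$$\mathbb E_wN_w(x)\le C\delta2^k+C\sum_{i\ge0}\min\big(1,2^{k-i(n-1)}\big)\le Ck.\tag{7}$$

**Weights.** For $x$ in the cell $S$, put
$$a_w(x)=\begin{cases}\mu(S)/2&\text{if $x$ is heavy or $w$-aligned},\\ \big(2C_1k^2N_w(x)\big)^{-1}&\text{otherwise}.\end{cases}$$
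This is admissible, by transversality and (6). If $x$ is heavy, then $\log(1/a_w(x))\le k+1$. If $x$ is light, then (7) and Jensen's inequality give
$$\mathbb E_w\log\frac1{a_w(x)}\le\frac1{2n}\log\frac1{\mu(S)}+C\log k .$$
Integrating against $\mu$ proves the lemma. $\square$

## 4. Proof of Lemma 2

Rescale so that $r=1$, and write $A=\operatorname{spt}\nu$. Put
$$\rho=\varepsilon^2,\qquad\tau=\kappa^{1/n}\rho,\qquad\text{so that }\varepsilon^3\le\tau\le1 .$$

**Step 1: the partition.** Let $\Omega$ be the union of all balls $B(y,t)$ with $\nu(B(y,t))>(t/\rho)^n$. These balls have radius less than $\rho$, and $\Omega$ is a bounded open set containing $A$.

Every ball of radius $\varepsilon/2$ has mass at most $\kappa$, and $2\rho\le\varepsilon/4$. The Vitali covering lemma therefore gives
$$|\Omega|\le C\rho^n,\qquad|\Omega\cap B(y,\varepsilon/4)|\le C\kappa\rho^n\quad(y\in\mathbb R^n).$$
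Since $\int_U|y-z|^{1-n}dz\le C|U|^{1/n}$ for every measurable $U$, we obtain
$$\int_\Omega|y-z|^{1-n}\,dz\le C\kappa^{1/n}\rho+C\varepsilon^{1-n}\rho^n\le C\tau\qquad(y\in\mathbb R^n).\tag{8}$$

Decompose $\Omega$ into disjoint half-open Whitney cubes $Q$, with
$$\operatorname{diam}Q\le\operatorname{dist}(Q,\Omega^c)\le4\operatorname{diam}Q.$$
Let $\mathcal Q$ be the induced partition of $A$. For $x\in A$, let $Q_x$ be its cube and put $\ell(x)=\operatorname{diam}Q_x$. The bound on $|\Omega|$ gives $\ell(x)\le C\rho<\varepsilon$. Some ball of radius $6\ell(x)$ centred outside $\Omega$ contains $Q_x$, so
$$\nu(Q_x)\le(6\ell(x)/\rho)^n.\tag{9}$$

On $B_x:=B(x,\ell(x)/2)$, the distance to $\Omega^c$ is comparable to $\ell(x)$. Hence the balls $B_x$ have overlap at most $C$ whenever their centres lie in distinct cubes. Fix $g\in C_c^\infty(\Omega)$ with $0\le g\le1$ and $g=1$ on every $B_x$.

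**Step 2: an approximate primitive of $g$.** Define a smooth function $f_w$ by
$$\widehat{f_w}(\xi)=\frac{\widehat g(\xi)}{\delta|\xi|+i\,w\cdot\xi}=\widehat g(\xi)\int_0^\infty e^{-t\delta|\xi|}e^{-it\,w\cdot\xi}\,dt .$$
The singularity at $0$ is integrable because $n\ge2$. The last integrand is the Fourier transform of a translated Poisson kernel, so $f_w\ge0$. Put
$$e_w=|g-\partial_wf_w|+2\delta|\nabla f_w| .$$
Then
$$g\le v\cdot\nabla f_w+e_w\qquad\text{whenever }|v-w|\le2\delta.\tag{10}$$

For a unit vector $\omega$, the number
$$\lambda=\mathbb E_w\frac{\delta}{\delta^2+(w\cdot\omega)^2}$$
does not depend on $\omega$. It is at most $C$, since $w\cdot\omega$ has bounded density near $0$. We have
$$\mathbb E_w\frac1{\delta|\xi|+i\,w\cdot\xi}=\frac\lambda{|\xi|},\qquad\mathbb E_w\left|\frac{\delta|\xi|}{\delta|\xi|+i\,w\cdot\xi}\right|^2=\lambda\delta .$$
The first identity shows that $\mathbb E_wf_w$ is a bounded multiple of the Riesz potential $g*|\cdot|^{1-n}$. The second, by Plancherel's theorem, controls both terms of $e_w$. Using (8), we get
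$$\mathbb E_wf_w(y)\le C\tau\quad(y\in\mathbb R^n),\qquad\mathbb E_w\|e_w\|_2^2\le C\delta\|g\|_2^2\le C\delta\rho^n.\tag{11}$$

**Step 3: maximal functions.** Write $\langle u\rangle_B$ for the mean of $u$ on $B$. Let $M$ be the Hardy–Littlewood maximal operator, and let $M_w$ be the uncentred one-dimensional maximal operator along lines parallel to $w$. Both are bounded on $L^2$, uniformly in $w$. For $x\in A$ define
$$F_w(x)=\sup_{\delta\ell(x)/40\le s\le\ell(x)}\langle f_w\rangle_{B(x,s)},\qquad G_w(x)=\inf_{Q_x}M_wMe_w,$$
and put $b_w=\tau+F_w+G_w$.

The supremum defining $F_w$ is at most $2^n$ times a sum over $O(k)$ dyadic radii. So (11) gives $\mathbb E_wF_w(x)\le Ck\tau$. By (9) and (11),
$$\mathbb E_w\int G_w^2\,d\nu\le C\rho^{-n}\,\mathbb E_w\|M_wMe_w\|_2^2\le C\delta\le C\tau^2.$$
Therefore
$$\mathbb E_w\int b_w\,d\nu\le Ck\tau.\tag{12}$$

**Step 4: the estimate for chains.** We claim that every nonempty transversal $(w,\delta)$-chain $\Gamma$ satisfies
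$$\sum_{x\in\Gamma}\ell(x)\le C\min\Big(1,\ \max_\Gamma b_w\Big).\tag{13}$$
We prove this by averaging (10) over a pencil of curves, a device familiar from Semmes's proofs of Poincaré inequalities.

Write $\Gamma=\{x_1,\dots,x_J\}$, with $t_i=w\cdot x_i$ increasing, and put $\ell_i=\ell(x_i)$. The interval $I=[t_1-1,t_J]$ has length at most 2. Choose a piecewise affine $\gamma:I\to\mathbb R^n$ with $\gamma(t_i)=x_i$ and $|\gamma'-w|\le\delta$. For $u$ in the unit ball of $\mathbb R^n$, put
$$d(t)=\min_i\big(\ell_i/8+\delta|t-t_i|\big),\qquad\gamma_u(t)=\gamma(t)+d(t)u .$$
Then $|\gamma_u'-w|\le2\delta$ almost everywhere, and $\gamma_u(t)\in B_{x_i}$ for $t\in[t_i-\ell_i/8,t_i]$. By bounded overlap,
$$\sum_i\ell_i\le C\int_Ig(\gamma_u(t))\,dt .$$
Since $g\le1$, this proves the first bound in (13).

For the second bound, apply (10) with $v=\gamma_u'$ and integrate over $I$. The term at the left endpoint can be dropped because $f_w\ge0$. Averaging over $u$ gives
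$$\sum_i\ell_i\le C\langle f_w\rangle_{B(x_J,d(t_J))}+C\int_I\langle e_w\rangle_{B(\gamma(t),d(t))}\,dt.\tag{14}$$

For every $i$ we have
$$\ell_J\le\operatorname{dist}(x_J,\Omega^c)\le5\ell_i+2|t_J-t_i|.$$
Hence $\delta\ell_J/40\le d(t_J)\le\ell_J$, and the first term in (14) is at most $CF_w(x_J)$.

For the second term, let $I_i$ be the set of $t\in I$ at which the index $i$ attains the minimum defining $d(t)$. Since $d$ is $\delta$-Lipschitz, $I_i$ is either empty or a closed interval containing $t_i$. For $t\in I_i$ and any $y\in Q_{x_i}$,
$$|\gamma(t)-y-(t-t_i)w|\le\ell_i+\delta|t-t_i|\le8d(t).$$
It follows that
$$\langle e_w\rangle_{B(\gamma(t),d(t))}\le9^n\,Me_w\big(y+(t-t_i)w\big).$$
Integrating in $t$ and taking the infimum over $y$, we see that the integral over $I_i$ is at most $9^n|I_i|\,G_w(x_i)$. A minimal subcover of $I$ by the intervals $I_i$ has total length at most $2|I|\le4$. So the second term in (14) is at most $C\max_\Gamma G_w$. This proves (13).

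**Step 5: weights.** Split a transversal chain into the part where $b_w>1$ and $O(k)$ parts on which $b_w$ lies in a dyadic subinterval of $[\varepsilon^3,1]$. Applying (13) to each part gives
$$\sum_{x\in\Gamma}\frac{\ell(x)}{b_w(x)}\le C_2k .$$
Thus $a_w=\ell/(C_2kb_w)$ is admissible. By (9), $\ell(x)\ge\rho\,\nu(Q_x)^{1/n}/6$. Jensen's inequality and (12) now give
$$\mathbb E_wh_w(\nu,\mathcal Q)\le\log\frac{Ck^2\tau}{\rho}+\frac1nH(\nu,\mathcal Q).$$
Since $\tau/\rho=\kappa^{1/n}$, the lemma follows. $\square$

## 5. Proofs of Theorems A and B

Fix $\delta$ as in Theorem D and put $\delta_0=\delta/2$. Partition the sphere into finitely many Borel sets of equal measure and diameter at most $\delta/10$ (see, for example, [9]). Let $m$ be their number, and choose $w_j$ in the $j$-th set.

A $(w_j,\delta_0)$-chain is a $(w,\delta)$-chain for every $w$ in the $j$-th set. So Theorem D has the following consequence. For every probability measure $\mu$ with finite support $A$, there are $a_1,\dots,a_m:A\to(0,1]$ such that $a_j$ has sum at most 1 on every $(w_j,\delta_0)$-chain, and
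$$\frac1m\sum_{j=1}^m\int\log\frac1{a_j}\,d\mu\le\frac{H(\mu)}n+C.\tag{15}$$

**Proof of Theorem A(1).** Let $\mu$ be uniform on a set $A$ of $N$ points. By (15) and Jensen's inequality, some $j$ satisfies $\sum_Aa_j\ge cN^{1-1/n}$.

For distinct points, write $x\prec y$ if $|P_{w_j}(y-x)|\le\delta_0\,w_j\cdot(y-x)$. This is a partial order whose chains are the $(w_j,\delta_0)$-chains. Let $u(x)$ be the largest sum of $a_j$ over a chain with top element $x$. The intervals
$$\big(u(x)-a_j(x),\,u(x)\big]\subset(0,1]$$
are disjoint for comparable points. Their total length is at least $cN^{1-1/n}$, so some number lies in at least that many of them.

The corresponding points are pairwise incomparable, so they satisfy $|w_j\cdot(x-y)|\le\delta_0^{-1}|P_{w_j}(x-y)|$. By Lipschitz extension they lie on an $L$-graph, with $L=1/\delta_0$.

Remove these points and repeat. Each step decreases the $n$-th root of the number of remaining points by at least $c/n$. Hence $CN^{1/n}$ steps suffice. $\square$

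**Proof of Theorem A(2).** First let $U$ be a union of $N$ disjoint cubes of the same side $s$. Cover their centres by $CN^{1/n}$ graphs, and thicken each graph to a slab of thickness $Cs$. These slabs cover $U$ and have total thickness at most $C|U|^{1/n}$.

A general set lies in an open set of measure less than $V$, which is a disjoint union of dyadic cubes. Group these cubes into finite unions $U_0,U_1,\dots$ with $|U_i|\le2^{-i}V$. Subdivide each $U_i$ into equal cubes, apply the first case, and sum over $i$. $\square$

**Proof of Theorem B.** We use the usual duality between entropy inequalities and Brascamp–Lieb inequalities (cf. [4]). Take $\delta_1=\delta_0/2$ and put
$$f_j(x)=\mathbb P_j\{\gamma:\operatorname{dist}(x,\gamma)\le1+\sqrt n\},\qquad F=\prod_jf_j^{1/m}.$$
The integral in the theorem is at most $\sum_{x\in\mathbb Z^n}F(x)^p$.

Choose an integer $K=K(n)$ so large that any $K$-separated set within distance $1+\sqrt n$ of a $\delta_1$-curve in direction $w$ is a $(w,\delta_0)$-chain. It suffices to bound $Z=\sum_AF^p$, where $A$ is a finite subset of one coset of $K\mathbb Z^n$ and $F>0$ on $A$.

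Apply (15) to $\mu(x)=F(x)^p/Z$. Integrating the chain inequality against $\mathbb P_j$ gives $\sum_Aa_jf_j\le1$. By Jensen's inequality,
$$\int\log\frac{a_j(x)f_j(x)}{\mu(x)}\,d\mu(x)\le0 .$$
Averaging over $j$ and using (15), we obtain
$$\int\log F\,d\mu+\frac1pH(\mu)\le C.$$
The left side equals $\frac1p\log Z$, which proves the inequality.

For the last assertion, the hypothesis gives $\mu(B(x,r))\le Cr\,\mathbb P_j\{\operatorname{dist}(x,\gamma)\le r\}$ for every $j$. Take the geometric mean over $j$ and apply the rescaled inequality. This bounds the functions $x\mapsto r^{-n}\mu(B(x,r))$ in $L^p$, uniformly in $r$. Now let $r\to0$. $\square$

## 6. The coordinate directions do not suffice

The failure of Theorem A(1) for coordinate directions is due to Alberti, Csörnyei and Preiss. Here is a short example that also applies to Theorem B.

**Proposition 3.** *Let $n\ge3$ and $\delta>0$. There are $\eta>0$ and sets of arbitrarily large finite cardinality $N$ which, for each $j\le n$, are unions of at most $N^{1-1/n-\eta}$ $(e_j,\delta)$-chains.*

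If $L\delta<1$, an $L$-graph in direction $e_j$ meets each such chain at most once. So Theorem A(1) fails for coordinate directions. For Theorem B, dilate the set until it is 2-separated and let $\mathbb P_j$ be uniform on curves through the chains. The integral is then at least $cN^{p\eta}$.

*Proof.* Fix an integer $q>1/\delta$, put $D=q^2+1$, and let $K$ be a large multiple of $D$. Define
$$A_\pm=\{(x,y)\in\mathbb Z^2\cap[0,K)^2:\ x\equiv\pm qy\pmod D\}.$$
Let $A\subset\mathbb R^3\subset\mathbb R^n$ consist of $A_+$ at height $0$ and $A_-$ at height $qD$. Each row and each column of each $D\times D$ block contains one point of each layer, so $\#A=2K^2/D$. Pairing the two points in each row of each block divides $A$ into $n_3=K^2/D$ chains in direction $e_3$, with parameter $1/q$.

In direction $e_1$, move within $A_\pm$ by steps $(q,\pm1)$. When a step would leave the range $0\le y<K$, jump instead to the point of the other layer in the same row, $D$ blocks to the right. Stop if the move would leave the range $x<K$. All moves have slope at most $1/q$, and each point has at most one predecessor.

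A point without a predecessor either has $x<q$, or lies in one of the first $D$ blocks of the row through which paths enter its layer. This gives $n_1\le2qK/D+2D$ chains. Steps $(\mp1,q)$ give the same bound for $n_2$. For large $K$,
$$n_1n_2n_3\le\big(q^2/D+o(1)\big)(\#A)^2<(\#A)^2 .$$
For $j>3$ use $n_j=\#A$ singletons. Then $\prod_jn_j<(\#A)^{n-1}$.

Our chains satisfy the defining inequality for $\delta$ strictly. If $\Gamma,\Gamma'$ are two such chains in one direction, so is $\Gamma+t\Gamma'$ for small $t>0$. Hence both cardinalities and numbers of chains multiply under the operation $(A,A')\mapsto A+tA'$.

Combine in this way the $n$ copies of $A$ obtained by cyclically permuting the coordinates. The result has $N_1=(\#A)^n$ points, and $\prod_j n_j<N_1^{1-1/n}$ chains in every coordinate direction. Its powers under the same operation prove the proposition. $\square$

## 7. Proof of Theorem C

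Let $\mathcal K$ be the convex set of symmetric matrices $S$ with $0\le S\le I$. Matrices carry the operator norm.

We use the following result of Gáspár [7, Lemma 2.5 and Proposition 3.1]. *If $K\subset\mathbb R^n$ is compact and $|K|<|B(0,\alpha)|$, then there is a polyhedral convex function $\varphi$ with $\operatorname{Lip}\varphi\le\alpha$ whose proximal map sends $K$ into the non-differentiability set of $\varphi$.*

The field $V=\mathrm{id}-\operatorname{prox}_\varphi$ is the gradient of the Moreau envelope of $\varphi$. Thus $|V|\le\alpha$ and $DV\in\mathcal K$ a.e. By the area formula, $I-DV$ is singular a.e. on $K$, so $\operatorname{div}V\ge1$ a.e. on $K$.

The same conclusions hold for any open set $U$ with $|U|<|B(0,\alpha)|$ in place of $K$. To see this, exhaust $U$ by compact sets, and use the Arzelà–Ascoli theorem and weak* convergence of derivatives.

**Lemma 4.** *Let $E$ be null, $Q$ an open cube, $\eta:Q\to(0,\infty)$ continuous, and $0<s\le1/(4n)$. There is a Lipschitz $u:Q\to\mathbb R^n$ with $|u|\le\eta$ and $\operatorname{dist}(Du,\mathcal K)\le2s$ a.e., which is smooth and satisfies $\operatorname{div}u\ge1/2$ on a neighbourhood of $E\cap Q$.*

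*Proof.* Given $\alpha>0$, choose an open $U\supset E$ of small measure and a field $V$ as above. Let $(\chi_i)$ be a smooth, locally finite partition of unity on $U$ with compact supports. Let $V_i$ be mollifications of $V$ at radii less than $\operatorname{dist}(\operatorname{spt}\chi_i,U^c)$, so small that
$$\sum_i\|V_i-V\|_\infty\big(1+\|\nabla\chi_i\|_\infty\big)\le\min(\alpha,s).$$
Put $V^\alpha=V+\sum_i\chi_i(V_i-V)$. Then $|V^\alpha|\le2\alpha$. By convexity, the partial sums have derivatives within $s$ of $\mathcal K$ a.e., and hence so does $V^\alpha$. On $U$, the field $V^\alpha=\sum_i\chi_iV_i$ is smooth and has divergence at least $1-ns$.

Now take a similar partition of unity $(\psi_i)$ on $Q$. Choose $\alpha_i$ so small that $2\alpha_i\le\eta$ on $\operatorname{spt}\psi_i$ and $\sum_i2\alpha_i\|\nabla\psi_i\|_\infty\le s$. Then $u=\sum_i\psi_iV^{\alpha_i}$ has the required properties. $\square$

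*Proof of Theorem C.* Put $s_k=2^{-k}/(4n)$, $L_0=1$ and $L_{k+1}=L_k+3s_k$. We construct $L_k$-Lipschitz maps $f_k:\mathbb R^n\to\mathbb R^n$, smooth on open sets $G_k$. Start with $f_0=0$ and $G_0=\mathbb R^n$.

Given $f_k$, partition $G_k$ into dyadic cubes of diameter at most $2^{-k}$ on which $Df_k$ oscillates by at most $s_k$. Let $W_k$ be the union of their interiors, and put $d_k=\operatorname{dist}(\cdot,W_k^c)$.

For each of these open cubes $Q$, write the value of $Df_k$ at its centre as $OH$, where $O$ is orthogonal and $H$ is symmetric with $0\le H\le L_kI$. Take $u$ from Lemma 4 with $\eta=2^{-k}d_k^2$ and $s=s_k$, and set
$$f_{k+1}=f_k-Ou\quad\text{on }Q.$$
Off $W_k$, set $f_{k+1}=f_k$. The map $f_{k+1}$ is continuous.

For $S\in\mathcal K$ we have $-I\le H-S\le L_kI$, so $\|O(H-S)\|\le L_k$. It follows that $f_{k+1}$ is $L_{k+1}$-Lipschitz. Let $G_{k+1}\subset W_k$ be the union of the neighbourhoods given by Lemma 4. It contains $E\cap W_k$, and
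$$\|Df_{k+1}-Df_k\|\ge\frac1{2n}\quad\text{on }G_{k+1}.\tag{16}$$
The functions $d_k$ decrease. Hence $f_k$ converges to a Lipschitz map $f$ with
$$|f-f_k|\le2d_k^2.\tag{17}$$

Let $\Pi_1,\Pi_2,\dots$ be the hyperplanes containing faces of dyadic cubes. Put $g=\sum_ic_i\operatorname{dist}(\cdot,\Pi_i)$, with $c_i>0$ so small that the series converges and $\operatorname{Lip}g<1/(4n)$. Since all terms are convex, $g$ is differentiable at no point of any $\Pi_i$. We claim that $f+ge_1$ is differentiable at no $x\in E$.

Suppose first that $x\notin W_k$ for some $k$, and take the least such $k$. Then $x\in G_k\setminus W_k$, so $x$ lies on some $\Pi_i$. By (17), $f$ is differentiable at $x$. Hence $f+ge_1$ is not.

Otherwise $r_k:=d_k(x)>0$ for all $k$, and $r_k\to0$. By (17),
$$|f(x+h)-f(x)-Df_k(x)h|\le s_kr_k+10r_k^2\qquad(|h|\le r_k).$$
If $f+ge_1$ had derivative $T$ at $x$, this would give
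$$\limsup_{k\to\infty}\|Df_k(x)-T\|\le\operatorname{Lip}g<\frac1{4n},$$
contradicting (16). $\square$
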